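# A structure theorem for fractal groups and iterated Galois groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an O'Nan–Scott type theorem for fractal groups acting on the $d$-adic tree. A topologically finitely generated primitive closed fractal group is affine, or weakly regular branch, or acts in product action with weakly branch factors. The logarithm of the order of its $n$th congruence quotient is either $O(n^2)$ or of exact order $d^{n/s}$ for an integer $s\ge1$. Primitivity is automatic in prime degree, so this covers the closure of every finitely generated self-replicating group of the binary tree.

Without assuming primitivity, we show that every weakly branch closed fractal group is weakly regular branch, and hence has positive Hausdorff dimension.

Lastly, we apply these results to the arithmetic and geometric iterated Galois groups of self-maps of varieties of any dimension.

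## 1. Introduction

Let $T$ be the $d$-adic tree of finite words in $X=\{0,\dots,d-1\}$, where $d\ge2$, and let $\partial T$ be its space of ends. A subgroup $G\le\operatorname{Aut}T$ is *fractal*, or *self-replicating*, if it is self-similar and level-transitive, and the stabilizer of each vertex induces all of $G$ on the subtree below that vertex. We write $\pi_n(G)$ for the action of $G$ on the $n$th level.

The iterated Galois groups of a rational function are closed fractal groups, and their arithmetic depends on how much they branch. Fariña-Asategui [5] proved that the constant field extension is finite when these groups are branch. Peng [11] proved the converse for post-critically finite maps over number fields. Branching itself has been established in particular families, through explicit generators, inertia groups or large monodromy; see [2, 9, 12, 16].

On the other hand, power maps, Chebyshev polynomials and Lattès maps give affine groups, which do not branch at all. The same contrast appears among automaton groups, between the Grigorchuk and Basilica groups on one side and the lamplighter group on the other.

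**Question 1.** Does fractality alone force a group to be either affine or close to branch?

As for finite permutation groups, one must first set imprimitive groups aside. A *self-similar block system* for $G$ is a closed $G$-invariant equivalence relation on $\partial T$ such that
$$vx\sim vy\iff x\sim y\qquad\text{for all }v\in T\text{ and }x,y\in\partial T.$$
We call $G$ *primitive* if equality and the universal relation are the only such systems. This holds whenever $\pi_1(G)$ is primitive (Lemma 2.3), and so whenever $d$ is prime.

We say that a closed fractal group $G$ is:

- *horizontal* if it is conjugate in $\operatorname{Aut}T$ to a subgroup of $\operatorname{Sym}(d)^{\mathbb N}$ acting letter by letter;
- *affine* if it has a closed normal subgroup $V$ which acts regularly on $\partial T$ and is isomorphic to $\mathbb Z_p^r$ or $\mathbb F_p[[t]]^r$;
- *of branching type with $s$ factors* if $\partial T$ is an open subset of a product of Cantor sets $\Omega_1\times\dots\times\Omega_s$, projecting onto each factor, with the following two properties. First, $G$ permutes the $s$ partitions of $\partial T$ into fibres of the projections. Second, for every $i$ and every non-empty open $U\subseteq\Omega_i$, some non-trivial element of $G$ changes only the $i$th coordinate, and only when that coordinate lies in $U$.

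Thus branching type with one factor means *weakly branch*: all rigid vertex stabilizers are non-trivial. The group $G$ is *weakly regular branch* over a subgroup $K\ne1$ if, for all $g\in K$ and $v\in T$, the automorphism acting as $g$ below $v$ and trivially elsewhere lies in $K$. Finally, $G$ is *topologically free* if no non-trivial element fixes a non-empty open subset of $\partial T$ pointwise.

Our main result answers Question 1.

**Theorem 2.** *Let $G\le\operatorname{Aut}T$ be a primitive closed fractal group. Assume that $G$ is topologically finitely generated, or that $G$ is not topologically free. Then exactly one of the following holds:*

1. *$G$ is horizontal or affine, and $\log|\pi_n(G)|=O(n^2)$;*
2. *$G$ is of branching type with $s\ge1$ factors, and $\log|\pi_n(G)|\asymp d^{n/s}$.*

*If $s=1$, then $G$ is weakly regular branch.*

No contraction, finite-state or solvability hypothesis is needed. A horizontal fractal group is never topologically finitely generated, since a finitely generated group has only finitely many homomorphisms to $\operatorname{Sym}(d)$. The gap in growth fails for imprimitive groups; see Remark 2.17. Groups that are both topologically free and not topologically finitely generated are not covered by Theorem 2.

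In prime degree the product structure is explicit. For $H\le\operatorname{Aut}T$, let $H^s$ act on $\partial T$ by *interleaving*: the $i$th factor acts on the subsequence of letters in positions congruent to $i$ modulo $s$.

**Corollary 3.** *Let $d$ be prime and let $G$ be a topologically finitely generated closed fractal group. If $G$ is not affine, then there are $s\ge1$ and a weakly regular branch closed fractal group $H$ such that, up to conjugation,*
$$B_1\times\dots\times B_s\le G\le H^s,$$
*where $H^s$ acts by interleaving and $1\neq B_i\trianglelefteq H$.*

*In particular, if $d=2$ and $\pi_3(G)=\pi_3(\operatorname{Aut}T)$, then $G$ is weakly regular branch and has positive Hausdorff dimension.*

Our methods also apply to imprimitive groups. Fariña-Asategui showed in [6, Theorem 3.6] that closed fractal branch groups are regular branch, a key input in [5]. We obtain the analogue for weakly branch groups. For the implication from positive Hausdorff dimension to weak branchness, see [7, Theorem C].

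**Theorem 4.** *Let $G\le\operatorname{Aut}T$ be any closed fractal group.*

1. *If $G$ is weakly branch, then $G$ is weakly regular branch and has positive Hausdorff dimension.*
2. *If $G$ is topologically finitely generated, then $G$ maps continuously onto an affine fractal group, or onto a weakly branch group acting on a spherically homogeneous tree.*

We now return to Galois groups. Let $Z$ be a geometrically integral variety over a field $\mathbb K$, and let $f:Z\dashrightarrow Z$ be a dominant separable map of degree $d\ge2$. The tree of preimages of the generic point carries an arithmetic iterated Galois group $G$ and a geometric one $H$. We have $G/H\cong\operatorname{Gal}(\mathbb L_\infty/\mathbb K)$, where $\mathbb L_\infty$ is the field of constants of the preimage tower.

The group $H$ is primitive if $f$ is geometrically indecomposable, for instance if $d$ is prime. We call $f$ *post-critically finite* if the tower is unramified over a dense open subset of $Z$.

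**Theorem 5.** *Assume that $H$ is primitive.*

1. *If $\operatorname{char}\mathbb K=0$ and $f$ is post-critically finite, then $H$ is affine or of branching type.*
2. *Let $\mathbb K$ have any characteristic. If $f$ is a polarized endomorphism of a geometrically normal projective variety and some critical divisor has infinite orbit, then $H$ is of branching type with $s\le\dim Z$ factors.*
3. *In both cases $G$ has the same type as $H$. In the affine case they have a common translation subgroup $V$, so $\operatorname{Gal}(\mathbb L_\infty/\mathbb K)$ is a subquotient of $\operatorname{Aut}V$. In the branching case*
$$\log|\pi_n(G)|\asymp\log|\pi_n(H)|\asymp d^{n/s},$$
*and if $s=1$ they are weakly regular branch over a common subgroup.*

By purity of the branch locus, (1) and (2) together cover every polarized endomorphism of a normal projective variety in characteristic zero with primitive $H$.

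The proofs treat projection to a subtree as a dynamical system on the compact space of closed subgroups. Compactness turns qualitative statements about normal subgroups into uniform ones, and invariant measures produce the translation subgroup in the affine case.

Several ingredients have antecedents. Burger and Mozes [3] developed an O'Nan–Scott type theory for locally quasi-primitive groups on unrooted trees. Locally normal subgroups and their centralizers come from Caprace, Reid and Willis [4]. The first half of the proof of Lemma 2.9 follows Reid [13]. Peng [11] also closes normal subgroups under sections and isolates coordinates by commutators, together with geometric input from rational maps. Affine tree automorphisms are studied in [14]. Horizontal groups appear in the work of Willis [15], which identifies closed fractal groups with scale groups.

*Organization.* Section 2 contains the group theory and the proofs of Theorems 2 and 4 and Corollary 3. Theorem 5 is proved in Section 3.

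*Notation.* Actions are on the right. All subgroups, including commutator subgroups, are taken to be closed. We write $\omega=000\cdots$, and $x[n]$ for the prefix of length $n$ of $x\in\partial T$. The symbol $\asymp$ means that the ratio lies between positive constants for large $n$.

## 2. The structure of fractal groups

In this section $G$ is a closed fractal group. We first study how projections act on normal subgroups, and show that finite and abelian normal subgroups lead to horizontal and affine groups. In the remaining case we construct the factors $\Omega_i$ and compute the growth.

### 2.1. Projections

The section $g|_v$ is defined by $(vw)^g=v^gw^{g|_v}$. We write $\operatorname{st}(v)$ and $\operatorname{St}(n)$ for the vertex and level stabilizers in $G$, and $\varphi_v:\operatorname{st}(v)\to G$ for the surjection $g\mapsto g|_v$. For $L\le G$ put
$$L|_v:=\varphi_v(L\cap\operatorname{st}(v)),\qquad \Phi L:=L|_0.$$
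Then
$$(L|_v)|_w=L|_{vw},\qquad [L|_v,L'|_v]\le[L,L']|_v,\qquad (L^g)|_{v^g}=(L|_v)^{g|_v}.\tag{2.1}$$
In particular, if $U$ normalizes $L$ then $U|_v$ normalizes $L|_v$.

We write $L_k\to L$ if, for each $n$, we have $\pi_n(L_k)=\pi_n(L)$ for large $k$. This makes the set of subgroups of $G$ a compact metrizable space. Projections and commutators are continuous. Inclusion, commuting and normalizing are closed conditions. A monotone sequence converges to its intersection or to the closure of its union.

Let $N$ be normal in a fractal group $P$. By (2.1), $N|_v$ is normal in $P$ and equals $\Phi^kN$ for every $v$ of level $k$. Let $e_k(N)$ be the common size of the orbits of $\Phi^kN$ on $X$. The orbits of $N$ on level $n$ have size
$$o_n(N)=e_0(N)\cdots e_{n-1}(N).$$
We call $N$ *active at level $k$* if $e_k(N)>1$. For $N\ne1$, let $\nu(N)$ be its first active level.

We use the standard construction of self-similar actions from virtual endomorphisms [10, Chapter 2].

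**Lemma 2.1.** *Let $Q$ be a profinite group, $Q_1$ an open subgroup of index $d'\ge2$ with right transversal $t_0=1,\dots,t_{d'-1}$, and $\varphi:Q_1\to Q$ a continuous epimorphism. The rule*
$$(aw)^g=b\,w^{\varphi(t_agt_b^{-1})},\qquad\text{where }Q_1t_ag=Q_1t_b,$$
*defines an action on the $d'$-adic tree with closed fractal image.*

Take $Q=G$, $\varphi=\varphi_0$ and $0^{t_a}=a$. The resulting action is conjugate to the original one by the map $\lambda$ given by $\lambda(aw)=(0\lambda(w))^{t_a}$. We call this *relabelling by $\{t_a\}$*. It changes neither $\omega$ nor $\Phi$.

### 2.2. Primitivity

Since $\Phi\operatorname{St}(k+1)\le\operatorname{St}(k)$, the subgroups $\Phi^k\operatorname{St}(k)$ decrease. Put
$$J:=\bigcap_{k\ge0}\Phi^k\operatorname{St}(k).$$

**Lemma 2.2.** *The normal subgroup $J$ is active at level $0$, and $\Phi J\ge J$.*

*Proof.* If $\operatorname{St}(k)=\operatorname{St}(k+1)$, then self-similarity gives $\operatorname{St}(k+1)=\operatorname{St}(k+2)$, and so on. This would make $G$ finite. Hence every $\Phi^k\operatorname{St}(k)$ is active at level $0$, and so is the limit $J$. Moreover,
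$$\Phi J=\lim\Phi^{k+1}\operatorname{St}(k)\ge\lim\Phi^{k+1}\operatorname{St}(k+1)=J.\qquad\square$$

Closed invariant equivalence relations correspond to subgroups $P\ge\operatorname{st}(\omega)$, the class of $\omega$ being $\omega^P$. We have $\{y:0y\in\omega^P\}=\omega^{\Phi P}$. By transitivity, the relation is therefore a self-similar block system exactly when $\Phi P=P$. In particular, relabelling preserves primitivity.

We call $G$ *quasi-primitive* if every normal subgroup $N\ne1$ with $\Phi N\le N$ is transitive on $X$.

**Lemma 2.3.**

1. *If $\pi_1(G)$ is primitive, then $G$ is primitive.*
2. *If $G$ is primitive, then $G$ is quasi-primitive.*
3. *$G$ maps onto a quasi-primitive fractal group on a $d'$-adic tree, with $2\le d'\le d$.*

*Proof.* (1) By Lemma 2.2, every $\Phi^kJ$ is transitive on $X$. So $J$ and $\Phi\operatorname{St}(1)$ are level-transitive, and $\operatorname{st}(\omega)\operatorname{St}(1)=\operatorname{st}(0)$. If $P\ge\operatorname{st}(\omega)$, it follows that $0^P$ is a block in $X$, so it is $\{0\}$ or $X$. If also $\Phi P=P$, then $\omega^P$ is respectively $\{\omega\}$ or $\partial T$.

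(2) Let $1\ne N\trianglelefteq G$ with $\Phi N\le N$. Put $P_0=G$ and $P_{k+1}=N\varphi_0^{-1}(P_k)$. These subgroups decrease, contain $N\operatorname{st}(\omega)$, and satisfy $\Phi P_{k+1}=P_k$. Their intersection is $\Phi$-fixed and moves $\omega$, so it is $G$. Thus $N\operatorname{st}(0)=P_1=G$.

(3) Suppose such an $N$ is intransitive on $X$. It is active at level $0$, since it contains every $\Phi^kN$. Apply Lemma 2.1 to the epimorphism $N\operatorname{st}(0)/N\to G/N$ induced by $\varphi_0$. This gives a fractal quotient of degree $d'$ with $2\le d'<d$, and we conclude by induction. $\square$

Let $G$ be quasi-primitive and $1\ne N\trianglelefteq G$. If $\Phi N=N$, then $N$ is level-transitive. If only $\Phi N\ge N$, then $\lim\Phi^kN$ is $\Phi$-fixed, so $e_k(N)=d$ for large $k$. Thus
$$\Phi N\ge N\ \Longrightarrow\ \Phi^kN\text{ is level-transitive for large }k.\tag{2.2}$$
In this case the orbits of $N$ on $\partial T$ are open.

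For quasi-primitive $G$ we fix $j$ such that $\Phi^jJ$ is level-transitive. Then
$$\text{every cylinder of level }n+j\text{ lies in one orbit of }\operatorname{St}(n).\tag{2.3}$$

### 2.3. Active levels and regular branching

**Lemma 2.4.** *Let $P$ be a fractal group without non-trivial finite normal subgroups. There is $\sigma$ such that every normal subgroup active at level $k$ is active at some level in $(k,k+\sigma]$.*

*Proof.* Otherwise we may project and pass to a limit. This gives $N\trianglelefteq P$ active at level $0$ and at no other level. Such an $N$ is non-trivial and acts faithfully on $X$, a contradiction. $\square$

Let $\mathcal S(P)$ be the set of normal subgroups of $P$ which are active in every interval of $\sigma$ consecutive levels. This set is compact and $\Phi$-invariant, and it does not contain $1$. For $1\ne N\trianglelefteq P$,
$$\Phi^kN\in\mathcal S(P)\text{ for }k\ge\nu(N),\qquad\nu(\Phi^kN)\le\max\{\nu(N)-k,\sigma\}\text{ for all }k.\tag{2.4}$$
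In particular, all orbits of $N$ on $\partial T$ are infinite, and no limit point of $(\Phi^kN)_k$ is trivial.

The next lemma will make branching uniform in the level.

**Lemma 2.5.** *Let $P$ be as in Lemma 2.4, and let $B\trianglelefteq P$ satisfy $\Phi^rB=B$ for some $r\ge1$. Assume that no two non-trivial normal subgroups of $P$ contained in $B$ commute. Let $K_r\ge K_{2r}\ge\cdots$ be non-trivial normal subgroups of $P$ contained in $B$, such that*
$$K_{n+m}\ge[\Phi^mK_n,K_m]$$
*for all positive multiples $n,m$ of $r$. Then $\nu(K_n)$ is bounded, and so $\bigcap K_n\ne1$.*

*Proof.* By compactness, $\nu([N,N'])$ is bounded over all $N,N'\in\mathcal S(P)$ contained in $B$. By (2.1) and (2.4), there is therefore a constant $c$ such that
$$\nu([N,N'])\le\max\{\nu(N),\nu(N')\}+c$$
for all non-trivial $N,N'\trianglelefteq P$ contained in $B$. Fix a positive multiple $m\ge c$ of $r$. Then
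$$\nu(K_{n+m})\le\max\{\nu(K_n)-m,\ \sigma,\ \nu(K_m)\}+c.$$
Induction gives $\nu(K_{km})\le\max\{\sigma,\nu(K_m)\}+c$ for all $k\ge1$. $\square$

*Proof of Theorem 4(1).* In a weakly branch group, every non-trivial normal subgroup contains the derived subgroup of some rigid level stabilizer [8, proof of Theorem 4], and rigid stabilizers satisfy no law [1]. So $G$ has no non-trivial finite normal subgroup, and no two non-trivial normal subgroups commute.

Put $K_n=\operatorname{rist}_G(0^n)|_{0^n}$. These are non-trivial, normal and decreasing. Let $a\in\operatorname{rist}_G(0^n)$ fix $0^{n+m}$, and let $b\in\operatorname{st}(0^n)$ satisfy $b|_{0^n}\in\operatorname{rist}_G(0^m)$. Then $[a,b]\in\operatorname{rist}_G(0^{n+m})$. Taking sections at $0^{n+m}$ gives $K_{n+m}\ge[\Phi^mK_n,K_m]$.

By Lemma 2.5, $K=\bigcap K_n$ is non-trivial. By normality and level-transitivity, $K$ consists of those $g$ whose copy below every vertex lies in $G$. Hence $G$ is weakly regular branch over $K$. Placing copies at the vertices of level $n$ gives $|\pi_{n+\nu(K)+1}(G)|\ge2^{d^n}$. So the Hausdorff dimension $\liminf\log|\pi_n(G)|/\log|\pi_n(\operatorname{Aut}T)|$ is positive. $\square$

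### 2.4. Horizontal and affine groups

**Lemma 2.6.** *A quasi-primitive group $G$ with a non-trivial finite normal subgroup is horizontal.*

*Proof.* A finite normal subgroup has only finitely many active levels. After projecting, we obtain $1\ne F\trianglelefteq G$ with $\Phi F=1$. This subgroup is transitive on $X$, so we may relabel by a transversal $\{t_a\}\subseteq F$.

For fixed $g$, the elements $t_agt_{a^g}^{-1}$ agree modulo $F\cap\operatorname{st}(0)\le\ker\varphi_0$. Thus all first-level sections of $g$ coincide. By induction the same holds on every level. $\square$

An abelian normal subgroup need not commute with its own projections. We overcome this by minimizing the growth of orbits.

**Lemma 2.7.** *Let $P\trianglelefteq G$ be fractal and without non-trivial finite normal subgroups. If $P$ has a non-trivial abelian normal subgroup, then it contains an abelian subgroup $V\ne1$ with $V\trianglelefteq G$ and $\Phi V=V$.*

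*Proof.* Let $\mathcal A$ be the set of abelian members of $\mathcal S(P)$. It is non-empty and compact, and invariant under $\Phi$ and under conjugation by $G$. Among the $\Phi$-invariant probability measures on $\mathcal A$, choose $\mu$ minimizing $\int\log e_0\,d\mu$, and let $\delta$ be the minimum.

We have $\Phi(A^g)=(\Phi A)^{g|_0}$, and the map $g\mapsto g|_0$ preserves Haar measure because $\varphi_0$ is onto. So, after averaging over $G$, we may assume that $\mu$ is also $G$-invariant.

We claim that the open set $\mathcal Z\subseteq\mathcal A^2$ of non-commuting pairs is $\mu\times\mu$-null. Suppose not. Since $\Phi^{-1}\mathcal Z\subseteq\mathcal Z$, the normalized restriction $\eta$ of $\mu\times\mu$ to $\mathcal Z$ is $\Phi$-invariant. Each marginal of $\eta$ is invariant and bounded by a multiple of $\mu$. It therefore occurs in a convex decomposition of $\mu$ into invariant measures, and so it is also minimizing.

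Push $\eta$ forward by $(A,A')\mapsto(A,A',[A,A'])$ to the compact space of triples $(A,A',C)$ with $C\trianglelefteq P$ and $C\le A\cap A'$. Let $\tilde\eta$ be a weak limit point of the Cesàro averages of this measure under $\Phi$. Then $\tilde\eta$ is invariant and projects to $\eta$. By (2.4), its third marginal is carried by $\mathcal A$. Hence
$$\int\log e_0(C)\,d\tilde\eta\ \ge\ \delta\ =\int\log e_0(A)\,d\tilde\eta=\int\log e_0(A')\,d\tilde\eta.$$
As $C\le A\cap A'$, invariance gives $e_k(C)=e_k(A)=e_k(A')$ for all $k$, almost surely. So the three groups have the same orbits on every level.

On each such orbit, $C$ induces a transitive abelian permutation group, which is its own centralizer. Both $A$ and $A'$ must induce this same group. Thus $A$ and $A'$ commute almost surely, contradicting $\eta(\mathcal Z)=1$. This proves the claim.

The members of $\operatorname{supp}\mu$ therefore commute pairwise, and they generate an abelian subgroup $V'\trianglelefteq G$ contained in $P$. Since $\Phi(\operatorname{supp}\mu)=\operatorname{supp}\mu$, we have $\Phi V'\ge V'$. Take $V=\lim\Phi^kV'$. $\square$

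**Proposition 2.8.** *A quasi-primitive group $G$ with a non-trivial finite or abelian normal subgroup is horizontal or affine, and $\log|\pi_n(G)|=O(n^2)$.*

*Proof.* Horizontal groups have $\log|\pi_n(G)|=O(n)$. Otherwise, Lemmas 2.6 and 2.7 give a $\Phi$-fixed abelian normal subgroup $V\ne1$. It is level-transitive, hence regular on $\partial T$. So $\varphi_0:V\cap\operatorname{st}(0)\to V$ is bijective. Its inverse $\theta$ is injective, with $|V:\theta V|=d$ and $\bigcap\theta^nV=1$.

The Sylow subgroups of $V$ and the subgroups $V[p]$ are $\Phi$-fixed and normal in $G$, so each is $1$ or $V$. Thus $V$ is pro-$p$, and it is torsion-free or of exponent $p$.

Let $t$ act as $\theta$. By Nakayama's lemma, $V$ is a finitely generated $\mathbb Z_p[[t]]$-module. It is a torsion module since $V/tV$ is finite. If $pV=0$, then $V$ is free over $\mathbb F_p[[t]]$, because $t$ is injective. If $V$ has no $p$-torsion, then Weierstrass preparation shows that a monic polynomial annihilates $V$, so $V\cong\mathbb Z_p^r$.

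Finally, $\pi_n(G)$ lies in the holomorph of a group of order $d^n$. That group has at most $n\log_2d$ generators, which gives the bound. $\square$

The next lemma is the only step of the classification that needs finite generation.

**Lemma 2.9.** *If $G$ is quasi-primitive, topologically finitely generated and topologically free, then $\Phi^jJ$ is abelian.*

*Proof.* Now $\varphi_0$ is injective; let $\theta:G\to\operatorname{st}(0)$ be its inverse. Let $I_m$ be the intersection of the open subgroups of index at most $m$. It is open and normal, and $\theta(I_m)\le I_m$.

Since $\theta$ maps $\operatorname{st}(\omega)$ onto itself, it permutes the finite image of $\operatorname{st}(\omega)$ in $G/I_m$. Thus no non-trivial $g\in\operatorname{st}(\omega)$ satisfies $\theta^k(g)\to1$.

Put $R=\Phi^jJ$. By the definition of $J$, we have $\theta^{k+j}R\le\operatorname{St}(k)$ for all $k$. So $R\cap\operatorname{st}(\omega)=1$ and $R$ is regular. The same argument applies to $\Phi R\ge R$, whence $\Phi R=R$.

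Writing $R(k)=R\cap\operatorname{St}(k)$, we get
$$\theta^{k+j}R\le R(k)\le\theta^kR,\qquad |R:\theta^kR|=d^k.$$
Fix $n\ge j$. The section $R(k)/R(k+n)$ has order at most $d^{n+j}$. It is therefore centralized by $I_m$ for $m=(d^{n+j})!$, independently of $k$. For large $k$ we have $R(k)\le I_m$, so the section is abelian. Hence $\theta^{k+j}[R,R]\le\theta^{k+n}R$, that is, $[R,R]\le\theta^{n-j}R$. Now let $n\to\infty$. $\square$

### 2.5. The factors

In Sections 2.5–2.7 we assume:

$(*)$ *$G$ is quasi-primitive, is not topologically free, and has no non-trivial finite or abelian normal subgroup.*

Put $M:=\lim\Phi^kJ$. This subgroup is normal, $\Phi$-fixed and level-transitive. We relabel by a transversal in $M$, which makes $M$ fractal.

**Lemma 2.10.** *$M$ has no non-trivial finite or abelian normal subgroup, and $C_G(M)=1$.*

*Proof.* Suppose that $F$ is a finite minimal normal subgroup of $M$. Distinct $G$-conjugates of $F$ commute. If $F$ is abelian, they generate an abelian normal subgroup of $G$. If not, choose $n$ with $\pi_n(F)$ non-abelian. Distinct conjugates then have distinct images in $\pi_n(G)$. So there are finitely many, and they generate a finite normal subgroup of $G$. Both cases contradict $(*)$.

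Lemma 2.7 now excludes abelian normal subgroups of $M$.

Let $C=C_G(M)$, so that $\Phi C\le C$. As $M$ is level-transitive, an element of $C$ fixing a vertex fixes its whole level. Hence $\Phi^kC\le\Phi^k\operatorname{St}(k)$, and $\bigcap\Phi^kC\le C\cap J\le Z(M)=1$. By (2.4), $C=1$. $\square$

In particular, two normal subgroups of $M$ commute if and only if they intersect trivially.

By compactness, there is $n$ such that $\pi_n(N)$ is non-abelian for every $N\in\mathcal S(M)$. A finite family of pairwise commuting non-trivial normal subgroups of $M$ can be projected into $\mathcal S(M)$. Its members then have distinct images under $\pi_n$. So such families have bounded size. **Let $s$ be their maximal size.**

Call $1\ne N\trianglelefteq M$ *prime* if no two non-trivial normal subgroups of $M$ contained in $N$ commute. Every member of a commuting family of size $s$ is prime.

**Proposition 2.11.** *There are pairwise commuting prime subgroups $B_1,\dots,B_s\trianglelefteq M$, permuted by $G$, and a permutation $\tau$ such that $\Phi B_i=B_{\tau(i)}$.*

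*Proof.* Take a commuting family $N_1,\dots,N_s$ and put $A_i=\bigcap_{l\ne i}C_M(N_l)$, with $A_1=M$ if $s=1$. Replacing $N_i$ by $A_i$ gives another commuting family, so $A_i$ is prime.

A prime subgroup meets at most one $N_l$ non-trivially, so it lies in some $A_i$. For $i\ne l$, the intersection $A_i\cap A_l$ commutes with the whole family and is therefore trivial. Thus the $A_i$ are exactly the maximal prime subgroups, and $G$ permutes them.

The subgroups $\Phi A_i$ form a commuting family of size $s$. So $\Phi A_i\le A_{\tau(i)}$ for a permutation $\tau$. Let $B_i$ be the decreasing intersection
$$B_i=\bigcap_{k\ge0}\Phi^kA_{\tau^{-k}(i)}.$$
It is non-trivial by (2.4), and $\Phi B_i=B_{\tau(i)}$ by continuity. By (2.1) and fractality, $G$ permutes the subgroups $\Phi^kA_1,\dots,\Phi^kA_s$ for each $k$. Hence it permutes the $B_i$. $\square$

For large $k$, the subgroup $\operatorname{St}(k)$ normalizes every $B_i$.

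### 2.6. Supports

A subgroup $L\le G$ is *locally normal* if it is normalized by some $\operatorname{St}(k)$. Its *support* is
$$\operatorname{supp}L:=\{x\in\partial T: x^L\text{ is infinite}\}.$$
Equivalently, $x\in\operatorname{supp}L$ if $L|_{x[n]}$ moves the next letter of $x$ for infinitely many $n$. We call such $n$ *active times*.

The support is a union of orbits of $\operatorname{St}(k)$, which are open and finite in number. So it is clopen. It does not change when $L$ is replaced by $L\cap\operatorname{St}(n)$.

For large $n$, the group $L\cap\operatorname{St}(n)$ fixes a chosen point in each $\operatorname{St}(k)$-orbit outside the support. Being normalized by $\operatorname{St}(k)$,
$$L\cap\operatorname{St}(n)\text{ fixes }\partial T\setminus\operatorname{supp}L\text{ pointwise for large }n.\tag{2.5}$$
So if the support is empty, then $L$ is finite. Its finitely many conjugates then generate a finite normal subgroup, by Dietzmann's lemma, and $L=1$ by $(*)$.

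**Lemma 2.12.** *Let $L$ and $L'$ be locally normal, and let $x\in\partial T$.*

1. *Every limit point of $(L|_{x[n]})_n$ is normalized by $M$.*
2. *If $L\le M$ and $x\in\operatorname{supp}L$, then no such limit point is trivial.*
3. *If $L,L'\le B_i$, then $\operatorname{supp}(L\cap L')=\operatorname{supp}L\cap\operatorname{supp}L'$.*

*Proof.* (1) The subgroup $L|_{x[n]}$ is normalized by $\Phi^n\operatorname{St}(k)\ge\Phi^{n-k}J$, and $\Phi^{n-k}J\to M$.

(2) A trivial limit point gives arbitrarily long gaps between consecutive active times. Take the active times at which these gaps begin, and pass to a limit of both $L|_{x[n]}$ and the corresponding tails of $x$. By (1), the limiting subgroup is normal in $M$. Along the limiting ray, its only active time is $0$. So it is active at level $0$ only, and hence is finite and non-trivial. This contradicts Lemma 2.10.

(3) We may assume that $L$ and $L'$ are normal subgroups of the same $\operatorname{St}(k)$, so that $[L,L']\le L\cap L'$. Let $x$ lie in both supports. Along a subsequence, $L|_{x[n]}$ and $L'|_{x[n]}$ converge to non-trivial normal subgroups $N,N'$ of $M$, contained in the same $B_l$. As $B_l$ is prime, $[N,N']\ne1$.

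If $x$ had finite orbit under $[L,L']$, then $[L,L']|_{x[n]}$ would fix the tail of $x$ for all large $n$. In the limit, $[N,N']$ would fix a point of $\partial T$. This is impossible for a non-trivial normal subgroup of the transitive group $M$. The reverse inclusion is clear. $\square$

**Lemma 2.13.** *Some $B_i$ contains a locally normal subgroup whose support is neither empty nor $\partial T$.*

*Proof.* By $(*)$, the pointwise stabilizer of some cylinder is non-trivial. It is locally normal, hence infinite. Let $L$ be its intersection with $\operatorname{St}(k)$, for large $k$, and put $D_i=B_i\cap\operatorname{St}(k)\ne1$. It suffices to show that $L\cap D_i\ne1$ for some $i$.

Otherwise $L$ commutes with every $D_i$. Choose $x\in\operatorname{supp}L$ and pass to limits along active times. We obtain a subgroup $N\ne1$, normalized by $M$, which commutes with limit points of the sequences $(\Phi^nD_i)_n$. By (2.4), these limit points form a commuting family of size $s$.

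Since $C_G(M)=1$, we have $N\cap M\ge[N,M]\ne1$. So $N\cap M$ extends the family, contradicting the choice of $s$. $\square$

Write $x\sim_iy$ if $x$ and $y$ lie in the same supports of locally normal subgroups contained in $B_i$. Let $p_i:\partial T\to\Omega_i$ be the quotient map. The space $\Omega_i$ is profinite, and $M$ acts transitively on it. The equivariant map $p_i$ is therefore open. The group $G$ permutes the relations $\sim_i$ as it permutes the $B_i$.

**Proposition 2.14.**

1. *For $a\in X$, we have $ax\sim_iay$ if and only if $x\sim_{\tau(i)}y$.*
2. *Every point of $\Omega_i$ has arbitrarily small neighbourhoods whose preimages are supports of locally normal subgroups contained in $B_i$.*
3. *$B_i$ acts faithfully on $\Omega_i$, and trivially on $\Omega_l$ for $l\ne i$.*
4. *If $G$ is primitive, then $(p_1,\dots,p_s)$ identifies $\partial T$ with an open subset of $\prod\Omega_i$, and $G$ is of branching type with $s$ factors.*

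*Proof.* (1) We have $ax\in\operatorname{supp}L$ if and only if $x\in\operatorname{supp}L|_a$. Projections of open subgroups are open, so $L|_a$ is locally normal. Conversely, any locally normal $L'\le B_{\tau(i)}$ is the projection of the locally normal subgroup $B_i\cap\varphi_a^{-1}(L')$.

(2) By Lemma 2.12(3), these supports are closed under finite intersections. A non-empty support $S$ is clopen, so it has finitely many $M$-translates. Take a minimal non-empty intersection of such translates. Its own translates are supports, they partition $\partial T$, and each lies in $S$ or in its complement. Thus complements of supports are unions of supports, and (2) follows.

(3) For $l\ne i$, the group $B_i$ centralizes every subgroup of $B_l$ and so preserves its support. Hence $B_i$ acts trivially on $\Omega_l$.

Let $N$ consist of those $g\in G$ with $x^g\sim_lx$ for all $x$ and $l$. Then $N\trianglelefteq G$, and $\Phi N\le N$ by (1). If $N\ne1$, then $\bigcap\Phi^kN$ is non-trivial by (2.4). It is also $\Phi$-fixed, hence transitive, and this contradicts Lemma 2.13. So $N=1$, which proves faithfulness. In particular $\Omega_i$ is infinite and, being homogeneous, is a Cantor set.

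(4) The intersection of the $\sim_i$ is a self-similar block system. It is not universal, so it is equality.

The subgroup $B=B_1\cdots B_s$ is normal in $G$ and satisfies $\Phi B\ge B$. By (2.2), its orbits are open. By (3), the image of the orbit $x^B$ is the product of the sets $p_i(x)^{B_i}=p_i(x^B)$, which are open. So the image of $\partial T$ is open. The required elements of small support are given by (2), (3) and (2.5). $\square$

### 2.7. Growth of the congruence quotients

Assume now that $G$ is also primitive. For large $n$, let $b_i(n)$ be the number of orbits of $\operatorname{St}(n)$ on $\Omega_i$. Their preimages in $\partial T$ are permuted transitively by $M$; we call them the *$(i,n)$-cells*.

**Lemma 2.15.** *There is $c$ such that any two points which lie in the same $(i,n+c)$-cell for every $i$ have the same prefix of length $n$. Moreover, $b_i(n)\asymp d^{n/s}$ for every $i$.*

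*Proof.* Say that $x$ is *$n$-close* to $y$ if for each $i$ there is $y_i\sim_iy$ with $y_i[n]=x[n]$. This holds if $x$ and $y$ share an $(i,n)$-cell for every $i$.

By compactness and Proposition 2.14(4), there is $c$ such that $(c+1)$-close points have the same first letter. By Proposition 2.14(1), deleting that letter from $(n+c)$-close points gives $(n+c-1)$-close points. The first assertion follows by induction.

The sequence $e_k(B_i)=e_0(B_{\tau^k(i)})$ is periodic, so $o_n(B_i)\asymp\rho_i^n$ for some $\rho_i>1$. The number $\rho_i$ is unchanged when $i$ is moved by $\tau$ or by $G$.

Together, $\tau$ and $G$ act transitively on the indices. Indeed, for a non-empty invariant set $I$, the group $\prod_{i\in I}B_i$ has open orbits by (2.2). It acts trivially on $\Omega_l$ for $l\notin I$, which would make $\Omega_l$ finite. So all $\rho_i$ equal one number $\rho$.

Points in a $B_i$-orbit differ only in the $i$th coordinate. By the first assertion, such an orbit meets at least $o_n(B_i)$ of the $(i,n+c)$-cells. By (2.3), it meets at most $o_{n+j}(B_i)$ of the $(i,n)$-cells. As $B_i$ has finitely many orbits on $\Omega_i$, we get $b_i(n)\asymp\rho^n$.

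The first assertion also gives $d^n\le\prod_ib_i(n+c)$. Conversely, the orbit $\omega^B$ is the product of the sets $p_i(\omega)^{B_i}$. So it meets at least $\prod_io_n(B_i)$ orbits of $\operatorname{St}(n+c)$. By (2.3), there are at most $d^{n+c+j}$ such orbits. Hence $\rho^s=d$. $\square$

**Proposition 2.16.** *We have $\log|\pi_n(G)|\asymp d^{n/s}$. The same estimate holds for the subgroup generated by the elements that fix some cylinder pointwise.*

*Proof.* For the upper bound, consider the open subgroup normalizing every $B_i$. For each $i$, it acts on the forest of $(i,k)$-cells with $k\le n+c$, ordered by inclusion. This forest has $O(d^{n/s})$ vertices. By (2.3), each vertex has at most $d^{j+1}$ children. So the automorphism group of the forest has order $\exp(O(d^{n/s}))$. By Lemma 2.15, an element acting trivially on all $s$ forests lies in $\operatorname{St}(n)$.

For the lower bound, fix $i$ and let $n,m$ range over the positive multiples of the order $r$ of $\tau$. Put $Y_n=p_i^{-1}(p_i(0^n\partial T))$, and define
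$$R_n=\{g\in B_i\cap\operatorname{st}(0^n): g\text{ fixes }\partial T\setminus Y_n\text{ pointwise}\},\qquad K_n=\Phi^nR_n.$$
The group $M\cap\operatorname{st}(0^n)$ normalizes $R_n$. So $K_n\trianglelefteq M$, and $K_n\le B_i$. By Proposition 2.14(2) and (2.5), the orbit of $\omega$ under $R_n$ is infinite. Hence $K_n\ne1$.

An element of $B_i$ fixes $x$ if and only if it fixes $p_i(x)$. Together with Proposition 2.14(1), this shows that for $g\in B_i\cap\operatorname{st}(0^n)$,
$$g\text{ fixes }Y_n\setminus Y_{n+m}\text{ pointwise}\iff g|_{0^n}\text{ fixes }\partial T\setminus Y_m\text{ pointwise}.$$
In particular $K_{n+m}\le K_m$.

Let $a\in R_n$ fix $0^{n+m}$, and let $b\in B_i\cap\operatorname{st}(0^n)$ satisfy $b|_{0^n}\in R_m$. Both preserve $Y_n$ and $Y_{n+m}$. The element $a$ is trivial outside $Y_n$, and $b$ is trivial on $Y_n\setminus Y_{n+m}$. So $[a,b]\in R_{n+m}$. Since $\Phi^nB_i=B_i$, taking sections gives
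$$K_{n+m}\ge[\Phi^mK_n,K_m].$$
By Lemma 2.5, there is $\ell$ such that $R_n\not\le\operatorname{St}(n+\ell)$ for every $n$.

By (2.3), $Y_n$ lies in a single $(i,n-j)$-cell, and these cells are unions of cylinders of level $n$. Conjugating by $M$, we obtain for each cell an element supported in it and acting non-trivially on level $n+\ell$. These elements generate a subgroup of $\pi_{n+\ell}(G)$ of order at least $2^{b_i(n-j)}$. For large $n$, each of them fixes a cylinder pointwise. $\square$

### 2.8. Proofs of the main results

*Proof of Theorem 2.* The group $G$ is quasi-primitive by Lemma 2.3. If it has a non-trivial finite or abelian normal subgroup, apply Proposition 2.8. Otherwise it satisfies $(*)$, by the hypothesis and Lemma 2.9. Then Propositions 2.14(4) and 2.16 apply. The last assertion is Theorem 4(1). $\square$

*Proof of Theorem 4(2).* By Lemma 2.3(3), we may assume that $G$ is quasi-primitive. It is not horizontal, so it is affine or satisfies $(*)$.

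In the latter case, let $I$ be a $G$-orbit of indices. Then $G$ acts transitively on $\bigsqcup_{i\in I}\Omega_i$. This space is the boundary of the rooted tree formed by the orbits of the subgroups $\operatorname{St}(n)$. By Proposition 2.14(2), (3) and (2.5), the image of $G$ has non-trivial rigid vertex stabilizers. $\square$

*Proof of Corollary 3.* The group $G$ is primitive and not horizontal, so we may assume $(*)$. As $d$ is prime, each $e_0(B_i)$ is $1$ or $d$.

Suppose that a cycle of $\tau$ of length $l\le s$ contains $a$ indices with $e_0(B_i)=d$. The proof of Lemma 2.15 gives $d^{a/l}=\rho=d^{1/s}$. Hence $a=1$ and $l=s$. We may thus index the $B_i$ by $\mathbb Z/s\mathbb Z$, so that $B_i$ is active exactly at the levels congruent to $i$. Then $\Phi B_i=B_{i-1}$. Conjugation preserves active levels, so each $B_i$ is normal in $G$.

Relabel by a transversal $\{t_a\}\subseteq B_0$. Put $t_a^{(0)}=t_a$, and choose $t_a^{(k+1)}\in B_{k+1}\cap\operatorname{st}(0)$ with section $t_a^{(k)}$ at $0$. In the new labelling,
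$$a_0a_1\cdots a_n\omega=\omega^{t_{a_n}^{(n)}\cdots\, t_{a_0}^{(0)}}.$$
By Proposition 2.14(3) and continuity, $p_i$ depends only on the letters in positions congruent to $i$. Since $(p_i)_i$ is injective, $p_i$ also determines these letters.

So every $g\in G$ is an interleaving $(h_0,\dots,h_{s-1})$, and
$$g|_a=(h_1,\dots,h_{s-1},h_0|_a).$$
Fractality of $G$ shows that its $s$ coordinate projections all equal one fractal group $H$. This group is weakly branch by Proposition 2.14, hence weakly regular branch by Theorem 4(1).

Finally, let $d=2$. If $G$ is affine, then $|\pi_3(G)|\le 8\cdot8<128$, because a $2$-group of automorphisms of an abelian group of order $8$ has order at most $8$. If $s\ge2$, then $\pi_2(G)$ is abelian. Both possibilities are excluded when $\pi_3(G)=\pi_3(\operatorname{Aut}T)$. $\square$

**Remark 2.17.** Every $s$ occurs, by interleaving $s$ copies of a weakly branch fractal group of prime degree.

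Primitivity cannot be dropped from Theorem 2. On the alphabet $\mathbb F_2^2$, consider all maps
$$(x_n,y_n)_{n\ge0}\longmapsto(x_n+a_n,\ y_n+P_n)_{n\ge0},$$
where $a_n\in\mathbb F_2$ and $P_n$ is any function of the letters $x_{n-k^2}$ with $1\le k^2\le n$. These maps form a closed fractal group $G$ which is not topologically free. It satisfies
$$\log_2|\pi_n(G)|=n+\sum_{k<n}2^{\lfloor\sqrt k\rfloor},$$
which is superpolynomial and subexponential.

## 3. Arboreal Galois representations in any dimension

In this section we prove Theorem 5. The geometry is needed only to supply finite generation in the first case and elements of small support in the second.

### 3.1. Fractality and constants

Let $t$ be the generic point of $Z$. Each $t_a\in f^{-1}(t)$ is again a generic point. So there is a $\mathbb K^{\mathrm{sep}}$-isomorphism of separable closures taking $t$ to $t_a$, and we use these isomorphisms to label the tree of preimages.

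The stabilizer of $t_a$ restricts onto the Galois group of the tower above $t_a$. Hence $G$ and $H$ are closed fractal groups. Moreover, an element and its sections act in the same way on constants, so
$$g|_v\in gH\qquad\text{for all }g\in G\text{ and }v\in T.\tag{3.1}$$
These are the arguments of [5, Sections 3.2 and 3.3], which do not use the dimension of $Z$.

### 3.2. Elements of small support

We give $\partial T$ its uniform probability measure.

**Lemma 3.1.** *Under the hypotheses of Theorem 5(2), let $m=\dim Z$. For every $n\ge1$, some $g_n\in H$ acts non-trivially on level $n$ and is trivial outside a clopen set of measure $O(d^{-n/m})$.*

*Proof.* We may assume that $\mathbb K$ is algebraically closed. Let $A$ be ample with $f^*A\equiv qA$, so that $d=q^m$. A prime divisor is *critical* if $f$ is not étale at its generic point; there are finitely many such divisors. Let $D$ be a critical divisor with infinite orbit, and put $D_n=f^n(D)$.

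Extend the valuation of $D_n$ to the whole tower, and let $I\le H$ be its inertia group. On the field attached to a vertex $v$ of level $k$, this valuation defines a prime divisor $E_v$ of $Z$ with $f^k(E_v)=D_n$. The group $I$ fixes $v$ if and only if $E_u$ is non-critical for every non-empty prefix $u$ of $v$. Some vertex of level $n$ has $E_v=D$, so $I$ acts non-trivially on that level.

An end moved by $I$ passes through a first vertex $v\neq\emptyset$ with $E=E_v$ critical. Since $D$ has infinite orbit, the level $k$ of $v$ is determined by $E$ and $n$, and $k-n$ depends only on $E$. By the choice of $v$, the multiplicity of $E$ in $(f^k)^*D_n$ is at most $d$. So the number of such vertices is at most $d\deg(f^k|_E)$.

The projection formula gives
$$\deg(f^k|_E)\,(A^{m-1}\cdot D_n)=q^{k(m-1)}(A^{m-1}\cdot E),$$
and $A^{m-1}\cdot D_n\ge1$. The cylinders below these vertices therefore have total measure $O(q^{k(m-1)}d^{-k})=O(q^{-n})$. Now sum over the critical divisors $E$. $\square$

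**Lemma 3.2.** *Let a primitive fractal group satisfy $(*)$. There is $\varepsilon>0$ such that every $g\notin\operatorname{St}(n)$ which fixes a cylinder pointwise moves a set of measure at least $\varepsilon d^{-n/s}$.*

*Proof.* Suppose that $B_i^g=B_l$ with $l\ne i$. Then $\sim_i$ and $\sim_l$ agree on the fixed cylinder. An open subgroup of $B_i$ preserves that cylinder and has infinite orbits. Distinct points of such an orbit are $\sim_l$-equivalent but not $\sim_i$-equivalent, a contradiction.

So $g$ acts on each $\Omega_i$. By Lemma 2.15, it moves some $(i,n+c)$-cell off itself. This cell has measure $1/b_i(n+c)\asymp d^{-n/s}$. $\square$

### 3.3. Proof of Theorem 5

(1) The group $H$ is a quotient of the geometric fundamental group of a smooth variety in characteristic zero. It is therefore topologically finitely generated, and Theorem 2 applies.

(2) By Lemma 3.1, $H$ is not topologically free, so Theorem 2 applies. A non-trivial horizontal element moves a set of measure at least $2/d$. The fixed set of a non-trivial affine map is empty or a coset of a proper closed subgroup, so it has measure at most $1/2$. Lemma 3.1 excludes both types.

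Thus $H$ satisfies $(*)$ and is of branching type. Lemmas 3.1 and 3.2 give $d^{-n/s}=O(d^{-n/\dim Z})$, whence $s\le\dim Z$.

(3) The group $G$ is primitive because it contains $H$.

Suppose that $H$ is affine. It is not horizontal, so by Lemma 2.6 it has no non-trivial finite normal subgroup. Lemma 2.7, applied with $P=H$, gives a $\Phi$-fixed abelian subgroup $V\le H$ which is normal in $G$. By the proof of Proposition 2.8, $V$ is a translation subgroup for both groups. So $G/H$ is a quotient of $G/V\le\operatorname{Aut}V$.

Suppose that $H$ is of branching type. Then $G$ is not topologically free and $\log|\pi_n(G)|$ grows exponentially. So $G$ is of branching type as well. By (3.1), every element of $G$ with a trivial section lies in $H$. Proposition 2.16 now gives $\log|\pi_n(G)|\asymp\log|\pi_n(H)|$, so the numbers of factors agree.

If $s=1$, let $G$ be weakly regular branch over $K$. Each $g\in K$ is a section of an element of $G$ which also has a trivial section. So $K\le H$ by (3.1), and $H$ is weakly regular branch over $K$ too. $\square$
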